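\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}

\title{Existence of constant mean curvature tori in homogeneous three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Constant mean curvature, Wente torus, Thurston geometry, period problem, Jacobi field}
\subjclass[2020]{53A10, 53C42}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We show that every homogeneous, and every closed, Riemannian three-manifold contains immersed tori of constant mean curvature $H$ for all large $H$. This extends Wente's counterexample to Hopf's problem to all eight Thurston geometries. In $\mathbb H^2\times\R$ we obtain infinitely many tori for each $H$ in the optimal range $H>\frac12$. We also prove that infinitely many Wente tori in $\R^3$ have nullity exactly six.
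\end{abstract}

\maketitle

\section{Introduction}

Whether a closed surface of constant mean curvature must be a sphere is a classical question, going back to Hopf. In $\R^3$ the answer has two halves. Hopf proved that immersed spheres of constant mean curvature are round. Wente \cite{W} found immersed tori, which were then described by Abresch \cite{A} and classified by Pinkall--Sterling \cite{PS} and Bobenko \cite{B}. The first half has since been carried over to all homogeneous three-manifolds, through work of Abresch--Rosenberg \cite{AR}, Daniel--Mira \cite{DM} and Meeks--Mira--P\'erez--Ros \cite{MMPR}; see also the survey \cite{FM}. This paper is about the second half.

\begin{definition}
An \emph{$H$-torus} in a Riemannian three-manifold is a two-sided immersion of a torus whose mean curvature, the average of the principal curvatures, equals the constant $H>0$.
\end{definition}

\begin{definition}
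An $H$-torus in $\R^3$ is \emph{nondegenerate} if each of its Jacobi fields is the normal component of a Killing field of $\R^3$.
\end{definition}

The problem is to decide whether every homogeneous three-manifold contains an $H$-torus. In $\mathbb H^2\times\R$, $\mathrm{Nil}_3$, $\widetilde{\mathrm{SL}}_2(\R)$ and $\mathrm{Sol}_3$ there is no rotational one, and to our knowledge no example was known. Our main result solves this problem.

\begin{theorem}\label{thm:general}
Let $M$ be a smooth Riemannian three-manifold whose isometry group acts cocompactly, for instance a homogeneous or a closed one. Then there is $H_0$ such that, for every $H\ge H_0$, $M$ contains an $H$-torus lying in a ball of radius $O(1/H)$.
\end{theorem}

In product spaces we reach every admissible mean curvature. Let $M^2(\kappa)$ be the complete simply connected surface of curvature $\kappa$.

\begin{theorem}\label{thm:product}
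Let $\kappa\neq0$ and $H>0$ satisfy $4H^2+\kappa>0$, and set $v_0=\max\{0,\,1-2H/\sqrt{4H^2+\kappa}\}$. For every reduced fraction $l/n\in(v_0,1)$ there is a real-analytic $H$-torus in $M^2(\kappa)\times\R$ made of $n$ congruent annuli, each obtained from the previous one by a rotation through $2\pi l/n$ about a vertical line. These tori have finite symmetry groups and form infinitely many congruence classes.
\end{theorem}

The hypothesis $4H^2+\kappa>0$ is necessary. Indeed, for $\kappa<0$ a closed surface touches from inside some vertical cylinder over a circle, and such a cylinder has mean curvature greater than $\sqrt{-\kappa}/2$. Theorem~\ref{thm:general} rests on the following property of the classical Wente tori.

\begin{theorem}\label{thm:nullity}
Infinitely many pairwise non-similar Wente tori in $\R^3$ have nullity six and are nondegenerate.
\end{theorem}

For space forms, tori of Wente type are known from \cite{B,UY}. In $\mathbb S^2\times\R$ there are rotational tori \cite{P} and tori of Delaunay type \cite{MT}, whereas closed embedded examples in $\mathbb H^2\times\R$ are spheres \cite{HH}. In general manifolds, Mazzeo--Pacard \cite{MP} construct thin tubes around a nondegenerate closed geodesic, for large $H$ away from certain resonant values. Small constant mean curvature spheres are constructed in \cite{Y,PX}. The Morse index of Wente tori was estimated by Rossman \cite{R}, but we know of no earlier determination of their nullity.

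\subsection{Idea of the proof}
We use the scheme by which Gruen \cite{G}, following Langer--Singer \cite{LS}, closes up non-planar $p$-elasticae without solving their equation explicitly. A Killing field provides an axis, and closedness becomes a condition on an axial drift and a rotation angle. The signs of the drift near the boundary of the parameter space force a connected set of zeros. The angle has different limits at the two ends of that set, so it takes rational values. Wente's original proof also used a continuity argument for two periods.

In Section~\ref{sec:prelim} we construct a two-parameter family of surfaces in $M^2(\kappa)\times\R$ whose Gauss map sends one family of coordinate lines to circles. For $\kappa=0$ these are Abresch's surfaces with planar curvature lines. In Section~\ref{sec:killing} we find a Killing field along an auxiliary curve and define the closing quantities $\Delta h$ and $\Delta\theta$. Sections~\ref{sec:h} and~\ref{sec:theta} study them and prove Theorem~\ref{thm:product}.

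The same Killing field is used again in Section~\ref{sec:jacobi}. There the recursion operator of Pinkall--Sterling \cite{PS} shows that an extra Jacobi field on a Euclidean torus forces a second angle to be rational. That angle is given by the formula for $\Delta\theta$ with a different, possibly complex, value of the curvature. We choose the torus so that this never happens, which proves Theorem~\ref{thm:nullity}. Section~\ref{sec:general} deduces Theorem~\ref{thm:general} by a reduction of the kind used in \cite{Y,PX}.

\section{Preliminaries}\label{sec:prelim}

Fix $\kappa\in\R$ and $H>0$ with $4H^2+\kappa>0$. Set $\delta=\kappa/(4H^2+\kappa)<1$ and $k=\sqrt{1-\delta}$. After rescaling the metric we have
\[
2H=k^2,\qquad \kappa=\delta k^2 .
\]
We write $e=(0,0,1)$. The next statement is a variant of Kenmotsu's formula \cite{K}; representations of this kind for other ambient spaces appear in \cite{AA,DFM}. We prove the version we need.

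\begin{proposition}\label{prop:rep}
Let $N:\R^2\to\mathbb S^2$ be real-analytic, and let $\nu=\langle N,e\rangle$ and $m=1-\delta\nu^2$. Suppose that $N_x\not\equiv0$ and
\begin{equation}\label{eq:hopf}
\langle N_x,N_y\rangle=0,\qquad |N_y|^2-|N_x|^2=m .
\end{equation}
Define
\[
\eta_1=\frac{-N_x+N\times N_y}{m},\qquad \eta_2=N\times\eta_1,\qquad h_i=\langle\eta_i,e\rangle,\qquad \alpha=\delta(h_2\,dx-h_1\,dy).
\]
Then there are a real-analytic conformal immersion $f=(\gamma,h):\R^2\to M^2(\kappa)\times\R$ of mean curvature $H$ and a positive orthonormal frame along $f$, with vertical third vector, as follows. In this frame $f_x$, $f_y$ and the unit normal have components $\eta_1$, $\eta_2$ and N, and the covariant derivative is $D=d+\alpha\,e\times$. The immersion and frame are unique up to orientation-preserving isometries of $M^2(\kappa)$ and vertical translations.
\end{proposition}

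\begin{proof}
Since $|N_y|>|N_x|$, we have $\eta_1\ne0$. Let
\[
\mathcal T=N_{xx}+N_{yy}+\frac{2\delta\nu}{m}(\nu_xN_x+\nu_yN_y)-\frac{\delta\nu}{m}|dN|^2e .
\]
Expanding the derivatives gives
\[
\frac2m\langle\mathcal T,N_x\rangle=\partial_x\frac{|N_x|^2-|N_y|^2}{m}+\partial_y\frac{2\langle N_x,N_y\rangle}{m}=0,
\]
and likewise $\langle\mathcal T,N_y\rangle=0$. The vectors $N_x,N_y$ span $N^\perp$ on a dense set, so $N\times\mathcal T=0$.

Put $\Lambda=|\eta_1|^2$, $\mathcal J=\langle N,N_x\times N_y\rangle$ and $e^\top=e-\nu N$. Then
\[
m^2\Lambda=|dN|^2+2\mathcal J,\qquad h_1\eta_1+h_2\eta_2=\Lambda e^\top,\qquad \nu_yN_x-\nu_xN_y=\mathcal J\,e\times N .
\]
These identities give
\begin{align*}
m(D_x\eta_2-D_y\eta_1)={}&-N\times(N_{xx}+N_{yy})+\frac{2\delta\nu}{m}\big(\mathcal J\,e\times N-N\times(\nu_xN_x+\nu_yN_y)\big)\\
&-\delta\nu m\Lambda\,e\times N\\
={}&-N\times\mathcal T=0 .
\end{align*}
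Next, $h_2\,e\times N+h_1e^\top=(1-\nu^2)\eta_1$, and hence
\[
-D_xN+N\times D_yN=\big(m-\delta(1-\nu^2)\big)\eta_1=2H\eta_1 .
\]
We differentiate $\eta_1=-N\times\eta_2$ and $\eta_2=N\times\eta_1$ and use the last two displays. This yields
\begin{equation}\label{eq:meancurv}
D_x\eta_1+D_y\eta_2=2H\Lambda N .
\end{equation}
The vertical part of \eqref{eq:meancurv} is $\partial_xh_1+\partial_yh_2=2H\Lambda\nu$. Therefore $d\alpha=-\kappa\langle\eta_1\times\eta_2,e\rangle\,dx\wedge dy$.

This equation and the horizontal part of $D_x\eta_2=D_y\eta_1$ are Cartan's structure equations for a map into the oriented frame bundle of $M^2(\kappa)$. They determine $\gamma$ and the frame up to an isometry. The vertical part of $D_x\eta_2=D_y\eta_1$ gives $h$ with $dh=h_1dx+h_2dy$. By \eqref{eq:meancurv} the mean curvature is $H$.
\end{proof}

\subsection{A two-parameter family}
Let $\mu>0$ and $b>-\mu$. Define $s,\beta,G$ as functions of $y$ by $s(0)=\beta(0)=0$, $G(0)=1$ and
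\begin{equation}\label{eq:y}
s'=\sqrt{1+2b\sigma+\mu^2\sigma^2},\qquad \beta'=\mu\sigma,\qquad G'=\mu G\sin s\cos s,\qquad\text{where }\sigma=\sin^2s .
\end{equation}
The radicand is positive, and $\delta$ does not appear. Let $B$ be the time in which $s$ increases by $\pi$. Then $G$ is $B$-periodic.

The functions $a_\pm=s'\pm\mu\sigma$ satisfy $a_\pm^2-1=2\sigma(b\pm\mu a_\pm)$ and $a_\pm'=2\sin s\cos s\,(b\pm\mu a_\pm)$. The second identity gives $b\pm\mu a_\pm=(b\pm\mu)G^{\pm2}$. Hence
\begin{equation}\label{eq:apm}
a_+a_-=1+2b\sigma,\qquad a_\pm^2-1=2(b\pm\mu)\sigma G^{\pm2}.
\end{equation}
We can therefore define a $2B$-periodic function $w(y)$ by $\sinh w=\sqrt{2(b+\mu)}\,G\sin s$. It satisfies
\begin{equation}\label{eq:w}
\cosh w=a_+,\qquad w'=\sqrt{2(b+\mu)}\,G\cos s,\qquad w''=(\mu-\cosh w)\sinh w .
\end{equation}

Our parameter space is $\mathcal S=\{(\mu,c):\mu>0,\ c_-(\mu)<c<c_+(\mu)\}$, where
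\[
c_-(\mu)=\begin{cases}\max\{-1,\mu/\delta\}&\text{if }\delta<0,\\-1&\text{if }\delta\ge0,\end{cases}
\qquad
c_+(\mu)=\begin{cases}0&\text{if }\delta\le0,\\ \min\{0,2\mu/\delta-1\}&\text{if }\delta>0.\end{cases}
\]
For $(\mu,c)\in\mathcal S$ we set $b=-\mu c-\frac\delta2(1-c^2)$ and
\[
Q(\xi)=2b+2\mu\xi+\delta(1-\xi^2)=(\xi-c)\big(2\mu-\delta(\xi+c)\big).
\]
The last factor is positive on $[c,1]$. In particular $2(b+\mu)=Q(1)>0$. Moreover
\begin{equation}\label{eq:disc}
\mu^2+2\delta b+\delta^2=(\mu-\delta c)^2,\qquad \mu-\delta c>0 .
\end{equation}
Let $t(x)$ solve $t''=-\mu\sin t+\delta\sin t\cos t$ with $t(0)=0$ and $t'(0)=-\sqrt{Q(1)}$. Then
\begin{equation}\label{eq:x}
t'^2=Q(\cos t).
\end{equation}
So $t$ oscillates between $\pm\arccos c$, and it is odd about $0$ and about its first positive zero $A$.

\begin{proposition}\label{prop:family}
Let $E=(\cos\beta,\sin\beta,0)$, $E^\perp=e\times E$ and $\phi(x,y)=2\arctan\big(G(y)\tan\frac{t(x)}2\big)$. Then
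\[
N=\cos s\,E+\sin s\,(\cos\phi\,E^\perp+\sin\phi\,e)
\]
satisfies the hypotheses of Proposition~\ref{prop:rep}.
\end{proposition}

\begin{proof}
Let $W_1=-\sin\phi\,E^\perp+\cos\phi\,e$ and $W_2=-\sin s\,E+\cos s\,(\cos\phi\,E^\perp+\sin\phi\,e)$. These vectors are orthonormal and $N\times W_2=W_1$. By \eqref{eq:y} we have $\phi_y\sin s=\beta'\cos s\sin\phi$, so
\begin{equation}\label{eq:dN}
N_x=\phi_x\sin s\,W_1,\qquad N_y=(s'+\beta'\cos\phi)\,W_2 .
\end{equation}
Put $F=\tan(t/2)$ and $P=FG$. Equation \eqref{eq:x} becomes
\[
4F'^2=2(b+\mu)+4(b+\delta)F^2+2(b-\mu)F^4 .
\]
Together with \eqref{eq:apm} this gives
\[
(1+P^2)^2\big(|N_y|^2-|N_x|^2\big)=(a_++a_-P^2)^2-4\sigma G^2F'^2=1+(2-4\delta\sigma)P^2+P^4 .
\]
The right side equals $(1+P^2)^2(1-\delta\sigma\sin^2\phi)=(1+P^2)^2m$.
\end{proof}

From now on $f=(\gamma,h)$ denotes the resulting immersion.

\section{Killing fields and polar coordinates}\label{sec:killing}

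A Killing field $J$ of $M^2(\kappa)$ has a rotation function $\rho$, with $\nabla_VJ=\rho V^\perp$ and $d\rho(V)=-\kappa\langle J,V^\perp\rangle$. Conversely, every solution of these equations along a curve extends to a Killing field. The quantity $\rho^2+\kappa|J|^2$ is constant. If it equals $\Omega^2>0$, then $J=\Omega\,\partial_\theta$ in suitably oriented polar coordinates about a zero of $J$.

\begin{proposition}\label{prop:rotation}
Let $\mu>0$ and $b>-\mu$, and suppose that $\Omega^2:=k^2(\mu^2+2\delta b+\delta^2)>0$. Let $Z(y)$ be a curve in $M^2(\kappa)$ with a positive orthonormal frame $(T,T^\perp)$ such that
\begin{equation}\label{eq:Z}
Z'=k^{-1}\sinh w\;T,\qquad \nabla_yT=k\cosh w\;T^\perp .
\end{equation}
Then the isometry that carries the frame at $y$ to the frame at $y+2B$ is a rotation through the angle
\begin{equation}\label{eq:theta}
\Delta\theta=2\Omega\int_0^\pi\frac{\sin^2s\,ds}{(1-\delta\sin^2s)\sqrt{1+2b\sin^2s+\mu^2\sin^4s}} .
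\end{equation}
\end{proposition}

\begin{proof}
For $J=J_1T+J_2T^\perp$ the Killing equations along $Z$ read
\begin{equation}\label{eq:killing}
J_1'=k\cosh w\,J_2,\qquad J_2'=-k\cosh w\,J_1+k^{-1}\sinh w\,\rho,\qquad \rho'=-\delta k\sinh w\,J_2 .
\end{equation}
By \eqref{eq:w} they are solved by
\[
J_1=k\sinh w,\qquad J_2=w',\qquad \rho=k(\mu-\delta\cosh w).
\]
Evaluating at $y=0$ gives $\rho^2+\kappa|J|^2=\Omega^2$, so $J=\Omega\,\partial_\theta$. Again by \eqref{eq:w},
\[
|J|^2=2(b+\mu)G^2(1-\delta\sigma)>0,\qquad \langle J,Z'\rangle=2(b+\mu)G^2\sigma .
\]
Thus $Z$ avoids the zeros of $J$, and its polar angle satisfies
\[
\theta'=\Omega\frac{\langle J,Z'\rangle}{|J|^2}=\frac{\Omega\,\sigma}{1-\delta\sigma}.
\]
Since $J_1,J_2,\rho$ are $2B$-periodic, the isometry in question preserves $J$. It is therefore the rotation through $\int_0^{2B}\theta'\,dy$ about the same center. Changing the variable to $s$ gives \eqref{eq:theta}.
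\end{proof}

By \eqref{eq:disc}, the proposition applies throughout $\mathcal S$, with $\Omega=k(\mu-\delta c)$. The second closing quantity is
\begin{equation}\label{eq:h}
\Delta h=\int_0^{2A}\cos t\,dx=4\int_c^1\frac{\xi\,d\xi}{\sqrt{(1-\xi^2)Q(\xi)}} .
\end{equation}
Both $\Delta\theta$ and $\Delta h$ are continuous on $\mathcal S$. For $\Delta h$ this follows from the substitution $\xi=c+(1-c)\sin^2u$.

\begin{lemma}\label{lem:closed}
The immersion $f(x+2A,y)$ is the vertical translate of $f(x,y)$ by $\Delta h$. The immersion $f(x,y+2B)$ is obtained from $f(x,y)$ by a rotation through $\Delta\theta$ about a vertical line. In particular, if $\Delta h=0$ and $\Delta\theta=2\pi l/n$, then $f$ defines an $H$-torus on $\R^2/(2A\Z\times2nB\Z)$.
\end{lemma}

\begin{proof}
Reflection in $x=0$ or in $x=A$ changes the sign of $\nu$ and fixes the horizontal part of $N$. It therefore preserves $\alpha$ and the horizontal part of $\eta_1dx+\eta_2dy$, and it reverses $dh$. By uniqueness in the structure equations, $\gamma$ is even about both lines. So $\gamma$ is $2A$-periodic and $h(x+2A,y)-h(x,y)$ is constant. On $y=0$, formula \eqref{eq:dN} gives $\eta_1=W_1$ and $h_1=\cos t$. This proves the first claim.

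The map $N(x,y+2B)$ differs from $N(x,y)$ by a fixed rotation about $e$. By uniqueness, $f(x,y+2B)$ differs from $f(x,y)$ by an isometry $\mathcal G$ of $M^2(\kappa)$ and a vertical translation. On $x=0$ we have $\phi=0$, $N_x=-\sinh w\,e$ and $N_y=\cosh w\,e\times N$. With $T=N\times e$, so that $T^\perp=N$, we obtain on this line
\begin{equation}\label{eq:profile}
\eta_1=e^we,\qquad \eta_2=e^wT,\qquad D_yT=(\cosh w-\delta e^w)\,T^\perp .
\end{equation}
Since $\eta_2$ is horizontal, the vertical translation is zero. Moreover $\mathcal G$ carries the frame $(T,T^\perp)$ at $y$ to the frame at $y+2B$.

Because $k^2+\kappa k^{-2}=1$, there is a distance $r_0$ with $\cos(\sqrt\kappa\,r_0)=k$ and $\sin(\sqrt\kappa\,r_0)/\sqrt\kappa=1/k$. Here the usual conventions apply for $\kappa\le0$. Let $Z=\exp_{\gamma(0,y)}(r_0T^\perp)$, with the frame transported along the normal geodesics. The signed speed of $Z$ and the turning rate of its frame are
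\[
ke^w-k^{-1}(\cosh w-\delta e^w)=k^{-1}\sinh w,\qquad k(\cosh w-\delta e^w)+\kappa k^{-1}e^w=k\cosh w .
\]
Thus \eqref{eq:Z} holds, and Proposition~\ref{prop:rotation} identifies $\mathcal G$.
\end{proof}

\section{The function $\Delta h$}\label{sec:h}

We first determine the sign of $\Delta h$ near the upper and lower boundaries of $\mathcal S$.

\begin{lemma}\label{lem:signs}
Let $\mathcal S\ni(\mu_j,c_j)\to(\mu,c)$ with $\mu>0$. If $c=c_-(\mu)$, then $\Delta h\to-\infty$. If $c=c_+(\mu)$, then $\liminf\Delta h>0$.
\end{lemma}

\begin{proof}
Split \eqref{eq:h} as $\Delta h=4(I_+-I_-)$, where $I_\pm\geq0$ are the contributions of $\pm\xi\ge0$. Let $Q$ be the limiting polynomial.

\underline{Case $c=c_-(\mu)$:} Here $c<0$ and $Q>0$ on $[0,1]$, so $I_+$ stays bounded. Either $c=-1$ or $Q'(c)=0$, so $(1-\xi^2)Q$ has a multiple zero at $c$. Fatou's lemma gives $I_-\to\infty$.

\underline{Case $c=c_+(\mu)$:} Here $c>-1$ and $2\mu-\delta(\xi+c)>0$ on $[c,0]$. So $I_-$ stays bounded, and it tends to zero if $c=0$. By Fatou's lemma, $\liminf I_+>0$. If $c<0$, then $Q(1)=0$, and Fatou's lemma gives $I_+\to\infty$.
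\end{proof}

\begin{proposition}\label{prop:continuum}
For any $0<\mu_1<\mu_2$, the set $\{\Delta h=0\}\subset\mathcal S$ contains a connected subset $\Gamma$ that meets both lines $\mu=\mu_1$ and $\mu=\mu_2$.
\end{proposition}

\begin{proof}
Write $c=c_-(\mu)+u\,(c_+(\mu)-c_-(\mu))$. By Lemma~\ref{lem:signs} and compactness of $[\mu_1,\mu_2]$, there is $\eps>0$ such that $\Delta h<0$ for $u=\eps$ and $\Delta h>0$ for $u=1-\eps$. Apply Theorem~\ref{thm:crossing} on $[\mu_1,\mu_2]\times[\eps,1-\eps]$.
\end{proof}

\section{The function $\Delta\theta$}\label{sec:theta}

The limits of $\Delta\theta$ at the two ends of $\mathcal S$ are uniform, so we need no further information about $\Gamma$. Note that $v_0=\max\{0,1-k\}$.

\begin{proposition}\label{prop:limits}
Uniformly in $c$, we have $\Delta\theta\to2\pi$ as $\mu\to\infty$, and $\Delta\theta\to2\pi v_0$ as $\mu\to0$.
\end{proposition}

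\begin{proof}
We use $\int_0^\pi(1-\delta\sigma)^{-1}ds=\pi/k$.

\underline{Case $\mu\to\infty$:} We have $-|\delta|\le b\le\mu+|\delta|$ and $\Omega/\mu\to k$. The function $\mu\sigma/\sqrt{1+2b\sigma+\mu^2\sigma^2}$ tends to $1$ for $\sigma>0$. It is at most $\sqrt2$ once $\mu^2\ge2\delta^2$. Dominated convergence in \eqref{eq:theta} gives $\Delta\theta\to2\pi$.

\underline{Case $\mu\to0$, $\delta\le0$:} Here $b>0$ and $0<\mu-\delta c\le\mu$. Hence $0<\Delta\theta\le2\pi k\mu$.

\underline{Case $\mu\to0$, $\delta>0$:} Since $-1<c<-1+2\mu/\delta$, we have $c\to-1$, $b\to0$ and $\Omega\to k\delta$. Therefore
\[
\Delta\theta\to2k\int_0^\pi\frac{\delta\sigma\,ds}{1-\delta\sigma}=2\pi(1-k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
\textbf{Step 1:} Let $l/n\in(v_0,1)$. By Proposition~\ref{prop:limits} there are $\mu_1<\mu_2$ such that $\Delta\theta<2\pi l/n$ on $\mu=\mu_1$ and $\Delta\theta>2\pi l/n$ on $\mu=\mu_2$. The connected set $\Gamma$ of Proposition~\ref{prop:continuum} then contains a point with $\Delta\theta=2\pi l/n$. Lemma~\ref{lem:closed} gives the torus.

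\textbf{Step 2:} The symmetry group of its image is compact. If this group were infinite, it would contain all rotations about some vertical line. By \eqref{eq:profile}, the horizontal curve $f(0,\cdot)$ has the non-constant geodesic curvature $\frac12-\delta+\frac12e^{-2w}$. Its rotated copies would thus fill an open subset of a horizontal slice. This is impossible, because $h$ is analytic and non-constant, so its level sets have measure zero. Hence the symmetry group is finite. Its order is at least $n$, and $n$ is unbounded, so there are infinitely many congruence classes.
\end{proof}

\section{The Jacobi operator}\label{sec:jacobi}

In this section the ambient space is $\R^3$, so $\delta=0$ and $H=\frac12$. By \eqref{eq:h}, $\sqrt\mu\,\Delta h$ depends only on $c$. By Lemma~\ref{lem:signs} it vanishes at some $c=-b_*$ with $b_*\in(0,1)$. We fix this value. Then $\Delta h=0$ for all $\mu>0$, and
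\[
b=b_*\mu,\qquad t(x)=\hat t(\sqrt\mu\,x),\qquad A=A_*/\sqrt\mu .
\]
Here $\hat t$ and $A_*$ do not depend on $\mu$, and $\hat t''=-\sin\hat t$, $\hat t'^2=2(b_*+\cos\hat t)$.

By \eqref{eq:hopf} and \eqref{eq:dN} we may define $\omega(x,y)$ by $\sinh\omega=-\phi_x\sin s$ and $\cosh\omega=s'+\beta'\cos\phi$. The induced metric is $e^{2\omega}(dx^2+dy^2)$, and the principal curvatures are $e^{-\omega}\sinh\omega$ and $e^{-\omega}\cosh\omega$. The Gauss equation and the Jacobi equation become
\begin{equation}\label{eq:jacobi}
\omega_{xx}+\omega_{yy}+\tfrac12\sinh2\omega=0,\qquad Lu:=u_{xx}+u_{yy}+\cosh(2\omega)\,u=0 .
\end{equation}
The function $\omega$ has periods $2A$ and $2B$, and
\begin{equation}\label{eq:axes}
\omega=0,\ \ \omega_y=-t'\ \text{ on } y=0,\qquad\qquad \omega=w,\ \ \omega_x=0\ \text{ on } x=0 .
\end{equation}
For $|\chi|=1$, let $K_\chi$ be the finite-dimensional space of complex solutions of $Lu=0$ with
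\[
u(x+2A,y)=u(x,y),\qquad u(x,y+2B)=\chi\,u(x,y).
\]
The complexified space of Jacobi fields on $\R^2/(2A\Z\times2nB\Z)$ is $\bigoplus_{\chi^n=1}K_\chi$.

Let $\Theta(\mu,\zeta)$ be the right side of \eqref{eq:theta} with $b=b_*\mu$ and with $\delta$ replaced by $\mu\zeta$, where $\zeta\in\C$ and $|\mu\zeta|<1$. It is defined up to sign. Put $r(\zeta)=\sqrt{1+2b_*\zeta+\zeta^2}$. Expanding the integrand as $\mu\to0$ gives, locally uniformly in $\zeta$,
\begin{equation}\label{eq:expansion}
\Theta(\mu,\zeta)=\pi\mu\,r(\zeta)\Big(1+\frac\mu4(\zeta-3b_*)+O(\mu^2)\Big).
\end{equation}
The rotation angle of our surface is $\Theta_0(\mu):=\Theta(\mu,0)$. It is analytic on $(0,\infty)$, with positive derivative by \eqref{eq:theta}.

\subsection{The trivial multiplier}

\begin{lemma}\label{lem:trivial}
If $\mu$ is small and $\operatorname{dist}(A/\pi,\Z)\ge\frac14$, then $\dim K_1\le2$.
\end{lemma}

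\begin{proof}
We use the variables $X=\sqrt\mu\,x\in\R/2A_*\Z$ and $Y=\pi y/B\in\R/2\pi\Z$, and $L^2$ norms on this fixed torus. From \eqref{eq:y},
\[
\varrho:=\pi^2/B^2=1+b_*\mu+O(\mu^2),\qquad s=Y+O(\mu),\qquad G=1+O(\mu).
\]
Since $\cosh2\omega=1+2\phi_x^2\sin^2s$, we have
\[
L=L_0+\mu V,\qquad L_0=\mu\partial_X^2+\varrho\,\partial_Y^2+1,\qquad V=2\hat t'(X)^2\sin^2Y+O(\mu).
\]
The eigenvalues of $L_0$ are $1-(\pi j/A)^2-\varrho\,l^2$ with $j,l\in\Z$. For $|l|\ge2$ they are at most $-3$. For $l=0$ their modulus is at least $\pi/(4A)=\pi\sqrt\mu/(4A_*)$.

Write $u\in K_1$ as $u=U_+(X)\sin Y+U_-(X)\cos Y+u^\perp$, where $u^\perp$ collects the modes with $|l|\ne1$. These eigenvalue bounds give $\|u^\perp\|=O(\sqrt\mu)\|u\|$. We project $Lu=0$ onto $\sin Y$ and $\cos Y$ and divide by $\mu$. This gives $\|\mathcal L_\pm U_\pm\|=O(\sqrt\mu)\|u\|$, where
\[
\mathcal L_+=\partial_X^2+\tfrac32\hat t'^2-b_*,\qquad \mathcal L_-=\partial_X^2+\tfrac12\hat t'^2-b_* .
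\]
Each of these operators has a kernel of dimension at most one, by Lemma~\ref{lem:pendulum}. If $\dim K_1\ge3$, we can choose $u\neq0$ with $U_\pm\perp\ker\mathcal L_\pm$. Then $\|u\|=O(\sqrt\mu)\|u\|$, which is absurd for small $\mu$.
\end{proof}

\subsection{The other multipliers}
Let $z=x+iy$, $\chi^2\ne1$ and $u\in K_\chi$. By \eqref{eq:jacobi}, the equations
\[
\varphi_z=2\omega_zu_z,\qquad \varphi_{\bar z}=-\tfrac14\sinh(2\omega)\,u
\]
are compatible. Since $\chi\neq1$, exactly one solution $\varphi$ has multiplier $\chi$ under $y\mapsto y+2B$. That solution is $2A$-periodic in $x$, because its $x$-period is a constant with multiplier $\chi$. Following \cite{PS}, we set
\[
\mathcal Ru=4(u_{zz}-2\omega_z\varphi).
\]
Differentiation gives $(\mathcal Ru)_{\bar z}=\sinh(2\omega)\varphi-\cosh(2\omega)u_z$ and then $L\mathcal Ru=0$. So $\mathcal R$ is an endomorphism of $K_\chi$. If $\mathcal Ru=\lambda u$, then
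\begin{equation}\label{eq:eigen}
u_{zz}=2\omega_z\varphi+\tfrac\lambda4u,\qquad \lambda u_{\bar z}=\sinh(2\omega)\varphi-\cosh(2\omega)u_z .
\end{equation}
It follows that $u_z^2-\varphi^2-\frac\lambda4u^2$ is constant. This constant has multiplier $\chi^2\ne1$, so
\begin{equation}\label{eq:null}
u_z^2-\varphi^2=\tfrac\lambda4u^2 .
\end{equation}

\begin{lemma}\label{lem:bound}
Let $I\subset(0,\infty)$ be a compact interval. There is $C_I$ such that $C_I^{-1}\le|\lambda|\le C_I$ whenever $\mu\in I$, $\chi^2\neq1$ and $\lambda$ is an eigenvalue of $\mathcal R$ on $K_\chi$.
\end{lemma}

\begin{proof}
Normalize the eigenvector by $\sup|u|=1$. By interior estimates, its derivatives up to order two are bounded in terms of $I$. By \eqref{eq:null}, $|\varphi|=O(1+|\lambda|^{1/2})$. The first equation in \eqref{eq:eigen} then gives $|\lambda|=O(1+|\lambda|^{1/2})$, which is the upper bound.

Let $\tilde\varphi=\sinh(2\omega)u_z-\cosh(2\omega)\varphi$. From \eqref{eq:eigen} and \eqref{eq:null},
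\[
\tilde\varphi^2=\lambda^2u_{\bar z}^2-\tfrac\lambda4u^2,\qquad \tfrac14u=2\omega_{\bar z}\tilde\varphi+\lambda u_{\bar z\bar z}.
\]
Hence $1=O(|\lambda|^{1/2})$, which is the lower bound.
\end{proof}

Write $\lambda=e^{2i\psi}$ with $\psi\in\C$, and put $C=\cos\psi$, $S=\sin\psi$ and
\[
p=2e^{-i\psi}(u_z\sinh\omega-\varphi\cosh\omega),\qquad q=2ie^{-i\psi}(u_z\cosh\omega-\varphi\sinh\omega).
\]
Then \eqref{eq:null} says $p^2+q^2+u^2=0$. Equations \eqref{eq:jacobi}, \eqref{eq:eigen} and the equations for $\varphi$ become
\begin{equation}\label{eq:lax}
\begin{aligned}
p_x&=\omega_yq+C\sinh\omega\;u,&\qquad p_y&=-\omega_xq-S\sinh\omega\;u,\\
q_x&=-\omega_yp-S\cosh\omega\;u,& q_y&=\omega_xp-C\cosh\omega\;u,\\
u_x&=-C\sinh\omega\;p+S\cosh\omega\;q,& u_y&=S\sinh\omega\;p+C\cosh\omega\;q .
\end{aligned}
\end{equation}
Let $M_1,M_2\in SO(3,\C)$ be the monodromies of this system along $[0,2A]\times\{0\}$ and $\{0\}\times[0,2B]$. By \eqref{eq:axes}, their traces are even in $C$ and in $S$. So they are entire functions of $d=S^2=-(\lambda-1)^2/(4\lambda)$.

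\begin{lemma}\label{lem:traces}
\begin{enumerate}
\item[(i)] We have $\operatorname{tr}M_1=\tau_1(d/\mu)$ for a non-constant entire function $\tau_1$ that does not depend on $\mu$.
\item[(ii)] The function $\tau_2(\mu,d):=\operatorname{tr}M_2$ is analytic on $(0,\infty)\times\C$. For $|\mu\zeta|<1$ it satisfies $\tau_2(\mu,\mu\zeta)=1+2\cos\Theta(\mu,\zeta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $y=0$, with $X=\sqrt\mu\,x$ and $\zeta=d/\mu$, the system is
\[
p_X=-\hat t'q,\qquad q_X=\hat t'p-\sqrt\zeta\,u,\qquad u_X=\sqrt\zeta\,q .
\]
It does not involve $\mu$. Pass to a frame of the $(q,u)$-plane that rotates with speed $\sqrt\zeta$, and integrate by parts. This gives $\tau_1(\zeta)=1+2\cos(2A_*\sqrt\zeta)+O(\zeta^{-1/2})$ as $\zeta\to+\infty$, so $\tau_1$ is not constant.

(ii) Analyticity follows from the analytic dependence of $w$ and $B$ on $\mu$. Let $d\in(0,1)$. On $x=0$, the system \eqref{eq:lax} is the Killing system \eqref{eq:killing} with $\delta=d$ and $k=C$, under the substitution $(p,q,u)=(\rho/(CS),-J_1,J_2)$. Recall here that $w$ depends only on $\mu$ and $b$. By Proposition~\ref{prop:rotation}, $M_2$ is conjugate to the action on Killing fields of a rotation through $\pm\Theta(\mu,d/\mu)$. This proves the formula for $d\in(0,1)$. Both sides are holomorphic in $|d|<1$, so it holds there as well.
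\end{proof}

\begin{proposition}\label{prop:finite}
For every compact interval $I\subset(0,\infty)$ there is a finite set $\mathcal Z\subset\C$ with the following property. Let $\mu\in I$ and $\chi^2\ne1$, and let $\lambda$ be an eigenvalue of $\mathcal R$ on $K_\chi$. Then $\zeta=-(\lambda-1)^2/(4\lambda\mu)$ belongs to $\mathcal Z$, and
\begin{equation}\label{eq:resonance}
\tau_2(\mu,\mu\zeta)=1+\chi+\chi^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
The vector $\mathbf v=(p,q,u)(0,0)$ is nonzero, since $u\not\equiv0$. It is a null vector with $M_1\mathbf v=\mathbf v$ and $M_2\mathbf v=\chi\mathbf v$. The last equation gives \eqref{eq:resonance}. An element of $SO(3,\C)$ that fixes a nonzero null vector is unipotent, so $\tau_1(\zeta)=3$. By Lemma~\ref{lem:bound}, $\zeta$ lies in a fixed disc. That disc contains only finitely many zeros of $\tau_1-3$.
\end{proof}

The value $\zeta=0$ corresponds to $\lambda=1$. By \eqref{eq:resonance} it can occur only for $\chi=e^{\pm i\Theta_0}$.

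\begin{lemma}\label{lem:jordan}
If $\mu$ is small and $\chi=e^{\pm i\Theta_0}$, then the generalized eigenspace of $\mathcal R$ on $K_\chi$ for $\lambda=1$ has dimension at most two.
\end{lemma}

\begin{proof}
For small $\mu$ we have $0<\Theta_0<\pi$, so $\chi$ is a simple eigenvalue of $M_2$ at $\lambda=1$. An eigenvector $u$ is determined by $\mathbf v$. Hence $\mathcal R$ has at most one Jordan block with eigenvalue $1$.

Suppose this block has size at least three. Then there is $u=u_0+\eps u_1+\eps^2u_2$ with $u_0\ne0$ and $\mathcal Ru=(1+\eps)u$ over the ring $\C[\eps]/(\eps^3)$. The derivation of \eqref{eq:lax} is linear and remains valid over this ring. So $M_2\mathbf v=\chi\mathbf v$ for a vector $\mathbf v$ with an invertible entry. Therefore
\[
\det(\chi-M_2)=(\chi-1)\big(\chi^2-(\tau_2-1)\chi+1\big)\equiv0\pmod{\eps^3}.
\]
Since $d=-\eps^2/4+O(\eps^3)$, this forces $\partial_d\tau_2(\mu,0)=0$. But Lemma~\ref{lem:traces} and \eqref{eq:expansion} give $\partial_d\tau_2(\mu,0)=-2\sin\Theta_0\,(\pi b_*+O(\mu))\ne0$.
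\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nullity}]
\textbf{Step 1:} Since $A=A_*/\sqrt\mu$, there is a compact interval $I$ on which Lemmas~\ref{lem:trivial} and~\ref{lem:jordan} both apply. Let $\mathcal Z$ be the set given by Proposition~\ref{prop:finite}. We use $v=\Theta_0(\mu)/2\pi$ as an analytic coordinate on $I$.

If $r(\zeta)=0$, then $\tau_2(\mu,\mu\zeta)=3$ for small $\mu$, and hence for all $\mu$. In that case \eqref{eq:resonance} cannot hold with $\chi\neq1$. Let $\mathcal Z'$ be the set of $\zeta\in\mathcal Z$ with $\zeta\,r(\zeta)\ne0$. For $\zeta\in\mathcal Z'$, the function $\mu\mapsto\tau_2(\mu,\mu\zeta)$ is non-constant by \eqref{eq:expansion}. After shrinking $I$, we can therefore write
\[
\tau_2(\mu,\mu\zeta)=1+2\cos\big(2\pi g_\zeta(v)\big),\qquad \zeta\in\mathcal Z',
\]
with analytic complex-valued functions $g_\zeta$.

\textbf{Step 2:} We claim that no $g_\zeta$ is affine. Otherwise, by analytic continuation, there are constants $a_0,a_1$ with $\tau_2(\mu,\mu\zeta)=1+2\cos(a_1\Theta_0(\mu)+a_0)$ for all $\mu>0$. Letting $\mu\to0$ shows that $a_0\in2\pi\Z$. Hence $\Theta(\mu,\zeta)=\pm a_1\Theta_0(\mu)$ for small $\mu$. However, \eqref{eq:expansion} gives
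\[
\frac{\Theta(\mu,\zeta)}{\Theta_0(\mu)}=r(\zeta)\Big(1+\frac{\mu\zeta}4+O(\mu^2)\Big),
\]
which is not constant.

\textbf{Step 3:} Let $n$ be a large prime. By Lemma~\ref{lem:rational} there is $\mu\in I$ with $v=l/n$ and $ng_\zeta(v)\notin\Z$ for all $\zeta\in\mathcal Z'$. By Lemma~\ref{lem:closed}, $f$ defines a torus on $\R^2/(2A\Z\times2nB\Z)$.

Let $\chi^n=1$ and $\chi\neq1$. Then $\chi^2\ne1$, and \eqref{eq:resonance} fails for every $\zeta\in\mathcal Z\setminus\{0\}$. So the only possible eigenvalue of $\mathcal R$ on $K_\chi$ is $1$. Consequently $K_\chi=0$ unless $\chi=e^{\pm i\Theta_0}$, and for each of these two values $\dim K_\chi\le2$. Together with Lemma~\ref{lem:trivial}, this shows that the nullity is at most six.

\textbf{Step 4:} No nonzero Killing field is tangent to the torus, because there is no rotational $H$-torus in $\R^3$. So the Killing fields induce six independent Jacobi fields, and the torus is nondegenerate. Its symmetry group is finite and has order at least $n$. Letting $n\to\infty$ gives infinitely many similarity classes.
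\end{proof}

\section{General ambient metrics}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix a torus $f:\Sigma\to\R^3$ from Theorem~\ref{thm:nullity}, with normal $N$ and mean curvature $\frac12$. Choose a ball $\mathcal B$ about the origin that contains it. Let $K$ be its space of Jacobi fields. The map $\xi\mapsto\langle\xi\circ f,N\rangle$ is an isomorphism from the Killing fields of $\R^3$ onto $K$.

\textbf{Step 1:} Let $g$ be the metric of $M$. For an orthonormal frame $F:\R^3\to T_pM$ and small $\eps$, set
\[
\iota_{\eps,F}(v)=\exp_p(\eps Fv),\qquad g_{\eps,F}=\eps^{-2}\iota_{\eps,F}^*\,g\quad\text{on }\mathcal B .
\]
These metrics depend smoothly on $(\eps,F)$, and they are Euclidean at $\eps=0$. The Jacobi operator of $f$ is an isomorphism from $K^\perp\cap C^{2,1/2}$ onto $K^\perp\cap C^{0,1/2}$. By the implicit function theorem there are unique small $u_{\eps,F}\in K^\perp$ and $\ell_{\eps,F}\in K$ such that
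\[
f_{\eps,F}=f+u_{\eps,F}N\quad\text{has mean curvature}\quad \tfrac12+\ell_{\eps,F}\quad\text{with respect to }g_{\eps,F}.
\]
They depend smoothly on $(\eps,F)$ and vanish at $\eps=0$. So $u_{\eps,F}$ and its derivative in $F$ are $O(\eps)$. The frame bundle is compact modulo isometries of $M$, so these statements hold uniformly in $F$.

\textbf{Step 2:} Let $\Phi_\eps(F)$ be the area of $f_{\eps,F}$ plus its algebraic volume, both with respect to $g_{\eps,F}$. The volume is the integral over $\Sigma$ of a primitive of the volume form on $\mathcal B$, where $\Sigma$ is oriented by $N$. The function $\Phi_\eps$ is invariant under the isometries of $M$. It therefore attains its maximum at some frame $F$.

\textbf{Step 3:} Let $\xi(v)=a+\mathsf Av$ be the Killing field of $\R^3$ with $\langle\xi\circ f,N\rangle=\ell_{\eps,F}=:\ell$. Move the base point of $F$ with velocity $\eps Fa$, and rotate the parallel transported frame with velocity $\mathsf A$. In the fixed chart $\iota_{\eps,F}$, the corresponding immersions into $M$ have variation field $\xi\circ f+O(\eps\|\ell\|)$. The first variation formula gives
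\[
0=d\Phi_\eps=-2\int_\Sigma\ell^2\,dA+O(\eps)\|\ell\|^2 .
\]
Hence $\ell=0$ when $\eps$ is small. Then $\iota_{\eps,F}\circ f_{\eps,F}$ has constant mean curvature $1/(2\eps)$ in $(M,g)$. It is smooth by elliptic regularity, and it lies in a ball of radius $O(\eps)$.
\end{proof}

We close with the limits of these results.

\begin{remark}
In $\mathrm{Nil}_3$, $\widetilde{\mathrm{SL}}_2(\R)$ and $\mathrm{Sol}_3$ we obtain tori only for large $H$, and we do not determine the optimal range. We also do not claim that the point of $\mathcal S$ found for a given $l/n$ in Theorem~\ref{thm:product} is unique, or that every Wente torus is nondegenerate.
\end{remark}

\appendix
\section{Appendix}

We prove the two elementary lemmas used in Section~\ref{sec:jacobi}.

\begin{lemma}\label{lem:pendulum}
On $2A_*$-periodic functions, each of $\mathcal L_+$ and $\mathcal L_-$ has a kernel of dimension at most one.
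\end{lemma}

\begin{proof}
The coefficients are even about $0$ and $A_*$. So each kernel splits into solutions with Dirichlet and with Neumann conditions on $[0,A_*]$, and each part has dimension at most one. We have $\mathcal L_-=\partial_X^2+\cos\hat t$ and $\mathcal L_+=\partial_X^2+3\cos\hat t+2b_*$. With $g=\sin(\hat t/2)$ one computes
\[
\mathcal L_-g=-\tfrac12(1+b_*)\,g,\qquad \mathcal L_+\sin\hat t=0,\qquad \mathcal L_+g'=\tfrac32(1+b_*)\,g' .
\]
The functions $g$ and $\sin\hat t$ vanish at $0$ and $A_*$, and nowhere in between. So $g$ belongs to the largest Dirichlet eigenvalue of $\mathcal L_-$. This eigenvalue is negative, and the Dirichlet kernel of $\mathcal L_-$ is trivial.

A nonzero Neumann solution of $\mathcal L_+U=0$ would be independent of $\sin\hat t$. By Sturm's separation theorem it would have exactly one zero in $(0,A_*)$. But $g'$ is a Neumann eigenfunction with exactly one zero and a nonzero eigenvalue. This contradicts the oscillation theorem.
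\end{proof}

\begin{lemma}\label{lem:rational}
Let $g_1,\dots,g_j$ be non-affine, real-analytic, complex-valued functions on an interval $I$. For every large integer $n$ there is $l\in\Z$ such that $l/n\in I$ and $ng_i(l/n)\notin\Z$ for all $i$.
\end{lemma}

\begin{proof}
Shrink $I$ so that each $g_i''$ takes its values in a closed disc not containing $0$. Let $W=W(j)$ be as in Theorem~\ref{thm:vdW}. For large $n$ there are $W$ consecutive integers $l$ with $l/n\in I$. Suppose that each of them admits an index $i$ with $ng_i(l/n)\in\Z$. Then one index $i$ serves for a progression $l-a,\,l,\,l+a$ with $0<a<W$. The number
\[
n\Big(g_i\big(\tfrac{l+a}n\big)-2g_i\big(\tfrac ln\big)+g_i\big(\tfrac{l-a}n\big)\Big)
\]
is then an integer. It also equals $a^2/n$ times an average of $g_i''$, so it is nonzero and of size $O(1/n)$. This is impossible for large $n$.
\end{proof}

\subsection{Classical results}

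\begin{theorem}[Crossing lemma]\label{thm:crossing}
Let a continuous function on a closed rectangle be negative on the bottom side and positive on the top side. Then its zero set contains a connected subset that meets the left and the right side.
\end{theorem}

\begin{theorem}[van der Waerden]\label{thm:vdW}
For every $j$ there is $W$ such that every coloring of $W$ consecutive integers with $j$ colors contains a monochromatic arithmetic progression of length three.
\end{theorem}

\begin{thebibliography}{99}
\bibitem{A} U. Abresch, \emph{Constant mean curvature tori in terms of elliptic functions}, J. Reine Angew. Math. 374 (1987), 169--192.
\bibitem{AR} U. Abresch and H. Rosenberg, \emph{A Hopf differential for constant mean curvature surfaces in $\mathbf S^2\times\mathbf R$ and $\mathbf H^2\times\mathbf R$}, Acta Math. 193 (2004), 141--174.
\bibitem{AA} R. Aiyama and K. Akutagawa, \emph{Kenmotsu type representation formula for surfaces with prescribed mean curvature in the 3-sphere}, Tohoku Math. J. 52 (2000), 95--105.
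\bibitem{B} A. I. Bobenko, \emph{All constant mean curvature tori in $R^3$, $S^3$, $H^3$ in terms of theta-functions}, Math. Ann. 290 (1991), 209--245.
\bibitem{DFM} B. Daniel, I. Fern\'andez and P. Mira, \emph{The Gauss map of surfaces in $\widetilde{\mathrm{PSL}}_2(\R)$}, Calc. Var. Partial Differential Equations 52 (2015), 507--528.
\bibitem{DM} B. Daniel and P. Mira, \emph{Existence and uniqueness of constant mean curvature spheres in $\mathrm{Sol}_3$}, J. Reine Angew. Math. 685 (2013), 1--32.
\bibitem{FM} I. Fern\'andez and P. Mira, \emph{Constant mean curvature surfaces in 3-dimensional Thurston geometries}, Proceedings of the ICM 2010, Vol. II, 830--861.
\bibitem{G} F. Gruen, \emph{Existence of closed non-planar $p$-elasticae}, arXiv:2609.02073 (2026).
\bibitem{HH} W.-T. Hsiang and W.-Y. Hsiang, \emph{On the uniqueness of isoperimetric solutions and imbedded soap bubbles in non-compact symmetric spaces, I}, Invent. Math. 98 (1989), 39--58.
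\bibitem{K} K. Kenmotsu, \emph{Weierstrass formula for surfaces of prescribed mean curvature}, Math. Ann. 245 (1979), 89--99.
\bibitem{LS} J. Langer and D. A. Singer, \emph{Knotted elastic curves in $\R^3$}, J. London Math. Soc. (2) 30 (1984), 512--520.
\bibitem{MT} J. M. Manzano and F. Torralbo, \emph{Horizontal Delaunay surfaces with constant mean curvature in $\mathbb S^2\times\R$ and $\mathbb H^2\times\R$}, Camb. J. Math. 10 (2022), 657--688.
\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Foliations by constant mean curvature tubes}, Comm. Anal. Geom. 13 (2005), 633--670.
\bibitem{MMPR} W. H. Meeks III, P. Mira, J. P\'erez and A. Ros, \emph{Constant mean curvature spheres in homogeneous three-manifolds}, Invent. Math. 224 (2021), 147--244.
\bibitem{PX} F. Pacard and X. Xu, \emph{Constant mean curvature spheres in Riemannian manifolds}, Manuscripta Math. 128 (2009), 275--295.
\bibitem{P} R. H. L. Pedrosa, \emph{The isoperimetric problem in spherical cylinders}, Ann. Global Anal. Geom. 26 (2004), 333--354.
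\bibitem{PS} U. Pinkall and I. Sterling, \emph{On the classification of constant mean curvature tori}, Ann. of Math. 130 (1989), 407--451.
\bibitem{R} W. Rossman, \emph{The Morse index of Wente tori}, Geom. Dedicata 86 (2001), 129--151.
\bibitem{UY} M. Umehara and K. Yamada, \emph{A deformation of tori with constant mean curvature in $\R^3$ to those in other space forms}, Trans. Amer. Math. Soc. 330 (1992), 845--857.
\bibitem{W} H. C. Wente, \emph{Counterexample to a conjecture of H. Hopf}, Pacific J. Math. 121 (1986), 193--243.
\bibitem{Y} R. Ye, \emph{Foliation by constant mean curvature spheres}, Pacific J. Math. 147 (1991), 381--396.
\end{thebibliography}

\end{document}
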